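\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\D{\mathscr D}
\def\RE{\mathbb R}
\def\ExM{\mathsf{Ext}_{\rm M}}
\def\Obl{\mathsf{Obl}}
\def\eps{\varepsilon}
\def\nG{\nabla_{\!\Gamma}}

\begin{document}

\title[Markovian Extensions and Oblique Reflection]{Markovian Extensions of Elliptic Operators as Limits of Oblique Derivative Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a second order elliptic operator in divergence form on a bounded domain of $\RE^n$, $n\ge3$, with smooth connected boundary. We classify all its Markovian realizations, with no assumption of symmetry or regularity on the boundary condition. Their domains are exactly the maximal linear spaces of functions that never have a boundary maximum of the kind occurring in Hopf's lemma. They form a compact space, and this space is the closure of the classical oblique derivative problems. Thus every Markovian boundary behaviour that can be imposed on $L$, including diffusion along the boundary, jumps between boundary points and gluing, is a limit of smooth oblique reflections with killing. The tangential part of the reflection field can be taken to be a gradient, and killing is not needed if the limit is conservative. On an arbitrary domain, every Markovian realization is a limit of oblique derivative problems on smooth subdomains.
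\end{abstract}

\maketitle

\section{Introduction}

We call an operator in $L^\infty(\Omega)$ Markovian if it is the adjoint of the generator of a strongly continuous semigroup of positive contractions in $L^1(\Omega)$. Let $L=\nabla\cdot a\nabla$ be elliptic on $\Omega\subset\RE^n$, with minimal and maximal realizations $A_{\min}$ and $A_{\max}$. A Markovian operator with $A_{\min}\subseteq A\subseteq A_{\max}$ describes one way of continuing the diffusion generated by $L$ after it has reached the boundary $\Gamma$. The classical way is oblique reflection with killing, that is, Poincar\'e's boundary condition
\begin{equation}\label{obl}
\gamma_1u+\beta\cdot\nG u-qu=0 .
\end{equation}
Here $\gamma_1$ is the inward conormal derivative, $\beta$ is a smooth tangent field and $q\ge0$ is smooth. The problem of finding all the other ways is an old one.

In 1952 Feller \cite{Fe} solved it on an interval. In 1959 Wentzell \cite{We} found the form that a boundary condition must have in higher dimension, on those functions in the domain of a Feller generator that are of class $C^2$. Besides the terms in \eqref{obl} it may contain a second order tangential operator, a L\'evy integral and a sojourn term. His condition is only necessary, and it says little when the domain contains few smooth functions. Sufficient conditions, under regularity hypotheses on the coefficients, were given by Sato and Ueno \cite{SU}, Bony, Courr\`ege and Priouret \cite{BCP}, Stroock and Varadhan \cite{SV} and many others; see \cite{Ta}, \cite{AKK}, \cite{CK}. Motoo \cite{Mo} decomposed a given process into the killed diffusion and a process on the boundary.

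In 1969 Fukushima \cite{Fu} classified the conservative \emph{symmetric} extensions of Brownian motion by Dirichlet forms on the Martin boundary. Posilicano \cite{P}, whose paper is our starting point, showed on smooth domains that the self-adjoint Markovian extensions are given by the closed sums of the Neumann form and a Markovian form on $\Gamma$. He derived Wentzell-type boundary conditions from this, and named arbitrary open sets as the final goal. These methods rest on symmetry, and so do not reach \eqref{obl}.

In 2017 Burdzy, Chen, Marshall and Ramanan \cite{BCMR} studied the limits of the conditions \eqref{obl} with $q=0$ for the Laplacian in simply connected planar domains. Their tools are conformal, and the picture is rigid: an obliquely reflected Brownian motion in the disc is determined by its stationary density and one real number.

Here we show that in dimension $n\ge3$ the limits of \eqref{obl} are \emph{all} the Markovian extensions, and we obtain from this a classification without symmetry. Let $d$ be the distance from $\Gamma$ and put $M(u):=\limsup_{d(x)\to0}u(x)$. We say that $u$ has a \emph{Hopf maximum} if
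\begin{equation}\label{hopf}
M(u)>0\quad\text{and}\quad u\le M(u)-\delta d\ \text{ on $\{d<\delta\}$, for some $\delta>0$.}
\end{equation}
Our main result (Theorem \ref{main}) is the following.

\smallskip\noindent
{\it Let $\Omega\subset\RE^n$, $n\ge3$, be bounded with smooth connected boundary. The domains of the Markovian extensions of $A_{\min}$ are the subspaces of $\D(A_{\max})$ that are maximal among those containing no function with a Hopf maximum. The Markovian extensions form a compact space for strong convergence of the semigroups in $L^1(\Omega)$. The operators defined by \eqref{obl}, with $\beta$ a gradient, are dense in it.}
\smallskip

In particular every extension classified in \cite{P}, however singular or non-local, is a limit of smooth local conditions of first order.

The first statement is a Markovian counterpart of Phillips' theorem on maximal dissipative operators \cite{Ph}. The closest precedent that we know for the last one is the theorem of Camar-Eddine and Seppecher \cite{CS}, who determined the closure of the diffusion energies in three dimensions by using thin conducting fibres. We also use thin channels to create non-local effects. Since no energy is available here, our proof relies on the maximum principle.

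Section 2 collects the definitions and standard facts. Section 3 treats a toy example, a family of extensions of finite rank, and approximates it by gradient fields whose basins of attraction are intertwined like the lakes of Wada. Section 4 reduces the general case to this example and proves the main theorem. Section 5 removes every hypothesis on the domain: each Markovian extension is a limit of oblique derivative problems on smooth subdomains (Theorem \ref{arb}), and so are processes that jump from the boundary into the interior (Theorem \ref{jumps}). Section 6 returns to Wentzell's conditions and gives examples.

We close with a remark on the hypotheses. As in \cite{P}, the semigroups act on functions on $\Omega$, so sojourn on $\Gamma$ is not considered. The assumption $n\ge3$ is essential for the construction in Lemma \ref{wada}, and we make no claim in the plane.

\section{Preliminaries}

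\subsection{Notations}
\begin{itemize}
\item All functions are real, and $n\ge3$. The matrix $a$ is smooth, symmetric and positive definite, and $L:=\nabla\cdot a\nabla$.
\item Unless an arbitrary domain is specified, $\Omega$ is a bounded domain with smooth connected boundary $\Gamma$, and the hypotheses on $a$ hold on $\bar\Omega$.
\item $\gamma_0$ is the trace, $\gamma_1$ the inward conormal derivative, $\nG$ the gradient on $\Gamma$ and $\sigma$ the surface measure.
\item $A_{\min}:=L|C_c^\infty(\Omega)$ and $A_{\max}:=L|\D$, where
\[
\D:=\{u\in L^\infty(\Omega):Lu\in L^\infty(\Omega)\}.
\]
Elements of $\D$ lie in $W^{2,p}_{\rm loc}(\Omega)$ for all $p<\infty$.
\item $\alpha$ always denotes a probability vector. For objects $u_1,\dots,u_m$ in a linear space we put $u_\alpha:=\sum_i\alpha_iu_i$.
\item $c,C$ are positive constants, and $X\asymp Y$ means $cY\le X\le CY$.
\end{itemize}

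\subsection{Markovian extensions}
The definitions in this subsection make sense on any open set. For a Markovian operator $A$ and $\lambda>0$ we write $R^A_\lambda:=(\lambda-A)^{-1}$, and $T^A_\lambda$ for the operator in $L^1(\Omega)$ whose adjoint is $R^A_\lambda$. Thus $R^A_\lambda$ is positive and $\lambda R_\lambda^A1\le1$. We call $A$ \emph{conservative} if $R^A_11=1$.

By $\ExM$ we denote the set of Markovian operators with $A_{\min}\subseteq A\subseteq A_{\max}$, the \emph{Markovian extensions}. The two inclusions amount to
\begin{equation}\label{proper}
R^A_1(1-L)\varphi=\varphi=T^A_1(1-L)\varphi,\qquad\varphi\in C_c^\infty(\Omega).
\end{equation}
The self-adjoint Markovian extensions of \cite{P} satisfy \eqref{proper}, so they define elements of $\ExM$. By the Hille--Yosida theorem, an operator between $A_{\min}$ and $A_{\max}$ belongs to $\ExM$ as soon as, for each $\lambda>0$, it has a positive weak$^*$ continuous resolvent with $\lambda R_\lambda1\le1$.

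We write $A_k\to A$ if $T_1^{A_k}\to T^A_1$ strongly. This convergence is metrizable. By the Trotter--Kato theorems \cite[III.4.8, III.4.9]{EN} it is equivalent to strong convergence of the semigroups in $L^1(\Omega)$, locally uniformly in time. It implies that $R^{A_k}_\lambda f\to R^A_\lambda f$ weak$^*$ for all $\lambda$ and $f$. In probabilistic terms, for any absolutely continuous initial law the laws at time $t$ converge in total variation.

We call $u\in\D$ a \emph{$\lambda$-subsolution} for $A$ if
\[
u\le R^A_\lambda(\lambda-L)u,
\]
and a \emph{subsolution} if this holds for all $\lambda>0$. If $u$ and $-u$ are $\lambda$-subsolutions, then $u\in\D(A)$.

\begin{lemma}\label{basic}
Let $A\subseteq A_{\max}$ be Markovian.
\begin{enumerate}
\item A $\mu$-subsolution is a $\lambda$-subsolution for every $\lambda<\mu$.
\item Let $w\in\D(A)$, let $S$ be a Borel set and let $b\ge0$. If $w\le b$ on $S$ and $(1-L)w\le0$ outside $S$, then $w\le b$ on $\Omega$.
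\item Every $v\in\D$ that is non-negative and tends to $0$ at $\Gamma$ is a subsolution.
\end{enumerate}
Statements {\rm(1)} and {\rm(2)} hold on arbitrary domains.
\end{lemma}

\begin{proof}
For $\lambda<\mu$ the operator $1-(\mu-\lambda)R_\mu$ has the positive inverse $E:=1+(\mu-\lambda)R_\lambda$.

(1) With $f=(\lambda-L)u$ we have $u-(\mu-\lambda)R_\mu u\le R_\mu f$. Apply $E$.

(2) This is the complete maximum principle. Put $V=\kappa1_S$ with $\kappa>0$. The inverse of $1+V-A$ is
\[
R^V=\sum_{j\ge0}\big(R_{1+\kappa}(\kappa-V)\big)^jR_{1+\kappa}.
\]
It is positive, and $R^V(1+V)\le1$ because $R_{1+\kappa}(1+V)\le1-R_{1+\kappa}(\kappa-V)$. By hypothesis $(1+V-L)w\le(b+C/\kappa)V$. Hence $w\le b+C/\kappa$, and we let $\kappa\to\infty$.

(3) Let $R^D_\mu$ be the Dirichlet resolvent. By the maximum principle, $R_\mu-R^D_\mu$ is a positive operator. With $f=(\lambda-L)v$ we get
\[
v=R^D_\mu f+(\mu-\lambda)R_\mu^Dv\le R^D_\mu f+(\mu-\lambda)R_\mu v .
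\]
Hence $v\le ER^D_\mu f$. As $\mu\to\infty$ we have $\mu R^D_\mu f\to f$ weak$^*$, so the right-hand side tends weak$^*$ to $R_\lambda f$.
\end{proof}

\subsection{Oblique derivative problems}
Fix $p>2n$. Let $A_{\beta,q}$ be the restriction of $A_{\max}$ to the functions in $W^{2,p}(\Omega)$ satisfying \eqref{obl}. By the $L^p$ theory \cite{ADN} and Hopf's lemma, $\lambda-A_{\beta,q}$ is invertible for $\lambda>0$, and its inverse extends to a bounded map from $L^p(\Omega)$ to $W^{2,p}(\Omega)$. Hopf's lemma also gives, for $u\in\D\cap W^{2,p}(\Omega)$,
\begin{equation}\label{comp}
\gamma_1u+\beta\cdot\nG u-qu\ge0\quad\Longrightarrow\quad u\text{ is a subsolution for }A_{\beta,q}.
\end{equation}
It follows that $A_{\beta,q}\in\ExM$. We put
\[
\Obl:=\{A_{\nG\phi,\,q}:\ \phi,q\in C^\infty(\Gamma),\ q\ge0\}.
\]

\begin{remark}\label{cons}
If $A_{\beta_k,q_k}\to A$ and $A$ is conservative, then $A_{\beta_k,0}\to A$. Indeed, write $T^{k}$ and $T^{k,0}$ for the two resolvents in $L^1$ at $\lambda=1$, and let $g\ge0$. Then $T^kg\le T^{k,0}g$ by \eqref{comp}, while $\|T^{k,0}g\|_1\le\|g\|_1=\lim_k\|T^kg\|_1$.
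\end{remark}

\subsection{The Dirichlet-to-Neumann operator}
Fix $\lambda>0$. Let $G$ be the Dirichlet Green function of $\lambda-L$, let $K$ be its Poisson operator, and let $P:=\gamma_1K$. By Hopf's lemma, $P1<0$ and $\gamma_1R^D_\lambda1>0$. The map $K:C^{1,1/3}(\Gamma)\to C^{1,1/3}(\bar\Omega)$ is bounded \cite[Theorems 8.33, 8.34]{GT}, so
\begin{equation}\label{schauder}
\|Pv\|_\infty\le C\|v\|_{C^{1,1/3}}.
\end{equation}
The bound $0\le G(x,y)\le C|x-y|^{2-n}$ of \cite{LSW} and rescaled Schauder estimates give, up to the boundary,
\begin{equation}\label{green}
|\nabla^l_{x,y}G(x,y)|\le C_l|x-y|^{2-n-l},\qquad l\ge0 .
\end{equation}
The constants are uniform under small smooth perturbations of the coefficients. By \cite{HS} and \cite{Zh},
\[
G(x,y)\asymp|x-y|^{2-n}\min\{1,\ d(x)d(y)|x-y|^{-2}\}.
\]
Hence the kernel $k(z,y):=\gamma_{1,z}\gamma_{1,y}G(z,y)$ on $\Gamma\times\Gamma$ satisfies
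\begin{equation}\label{kernel}
k(z,y)\asymp|z-y|^{-n}.
\end{equation}
If $v\in C^{1,1/2}(\Gamma)$ and $\nG v(z)=0$, then
\begin{equation}\label{levy}
Pv(z)=v(z)P1(z)+\int_\Gamma\big(v(y)-v(z)\big)k(z,y)\,d\sigma(y).
\end{equation}
This is clear when $v$ is constant near $z$. In general, cut off $v-v(z)$ in a ball of radius $r$ about $z$. The part removed has $C^{1,1/3}$ norm $O(r^{1/6})$, so \eqref{schauder} applies.

\subsection{A minimax lemma}
\begin{lemma}\label{minimax}
Let $v_1,\dots,v_m$ be continuous functions on a compact manifold $\Gamma$, and let $b_{ij}$, $1\le i\le m$, $0\le j\le N$, be real numbers. Suppose that $\max_\Gamma v_\alpha<\max_jb_{\alpha j}$ for every $\alpha$. Then there is a smooth partition of unity $t_0,\dots,t_N$ such that $v_i\le\sum_jb_{ij}t_j$ for all $i$.
\end{lemma}

\begin{proof}
Fix $z\in\Gamma$. The minimax theorem for the matrix $(b_{ij}-v_i(z))$ gives a probability vector $t$ with $v_i(z)<\sum_jb_{ij}t_j$ for all $i$. The same vector works near $z$. Patch finitely many such vectors with a smooth partition of unity.
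\end{proof}

\section{A toy example: extensions of finite rank}

Let $p_1,\dots,p_N$ be distinct points of $\Gamma$. Let $\theta_0,\dots,\theta_N$ be a smooth partition of unity on $\Gamma$ with $\theta_j=1$ near $p_j$ for $1\le j\le N$. Consider the restriction $A_\theta$ of $A_{\max}$ to the functions in $W^{2,p}(\Omega)$ such that
\[
\gamma_0u=\sum_{j=1}^Nu(p_j)\,\theta_j,\qquad\gamma_1u(p_j)=0,\quad1\le j\le N .
\]
A particle that hits $\Gamma$ at $z$ is killed with probability $\theta_0(z)$, and re-enters $\Omega$ through $p_j$ with probability $\theta_j(z)$.

Fix $\lambda>0$. By \eqref{levy}, the $N\times N$ matrix $Q_{lj}:=P\theta_j(p_l)$ has non-negative entries off the diagonal, and its row sums $P1(p_l)-P\theta_0(p_l)$ are negative. Hence $(-Q)^{-1}$ exists and has non-negative entries. The resolvent is given by the Kre\u\i n-type formula
\[
R^{A_\theta}_\lambda f=R^D_\lambda f+\sum_{j,l=1}^NK\theta_j\,(-Q)^{-1}_{jl}\,\gamma_1R^D_\lambda f(p_l).
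\]
It follows that $u=R^D_\lambda f+K\sum_{j=0}^Nb_j\theta_j$ is a $\lambda$-subsolution whenever $b_0\le0$ and $\gamma_1u(p_j)\ge0$ for $1\le j\le N$. Taking $u=-1$ we see that $A_\theta\in\ExM$.

We now imitate $A_\theta$ by a strong gradient field with a sink at each $p_j$. The basin of $p_j$ has to be connected, and it has to occupy the proportion $\theta_j(z)$ of the boundary near every point $z$. This is possible because $\dim\Gamma\ge2$.

\begin{lemma}\label{wada}
There is a sequence of $(N+1)$-tuples $(\chi_0,\dots,\chi_N)$ of smooth functions from $\Gamma$ to $[0,1]$, with pairwise disjoint supports, such that:
\begin{enumerate}
\item each $\chi_j$ has exactly one critical point in $\{\chi_j>0\}$, and equals $1$ there; for $j\ge1$ this point is $p_j$;
\item along the sequence, $\chi_j\to\theta_j$ weak$^*$ in $L^\infty(\Gamma)$, and, for $j\ge1$, $\chi_j\to1$ in $C^2$ on a fixed neighbourhood of $p_j$.
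\end{enumerate}
\end{lemma}

\begin{proof}
By a ball we mean a smoothly embedded closed ball of dimension $n-1$ in $\Gamma$. For $j\ge1$ fix a ball $E_j$ about $p_j$ on which $\theta_j=1$, and give it the colour $j$.

Divide the rest of $\Gamma$, up to a null set, into finitely many open sets of small diameter. Fill each such set $O$, up to a small fraction of its measure, with finitely many disjoint balls, each of measure much smaller than $\sigma(O)$. Colour them so that every colour occurs and those of colour $j$ have total measure close to $\int_O\theta_j\,d\sigma$. In this way the indicator function of the union of the balls of colour $j$ can be made arbitrarily weak$^*$ close to $\theta_j$.

Since $\Gamma$ is connected and of dimension at least two, the complement of finitely many disjoint balls is connected. So two balls of the same colour can be joined by an embedded arc that meets them transversally at its end points and is otherwise disjoint from all the balls. A thin regular neighbourhood of the two balls and the arc is again a ball, disjoint from the others. After finitely many such steps we have disjoint balls $U_0,\dots,U_N$. The ball $U_j$ contains all the balls of colour $j$, and exceeds their union by a set of arbitrarily small measure.

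Identify $U_j$ with the closed unit ball of $\RE^{n-1}$, with $p_j$ as the origin if $j\ge1$. Put
\[
\chi_j(\xi):=\exp\Big(-\frac{s|\xi|^2}{1-|\xi|^2}\Big)\quad\text{for }|\xi|<1,
\]
and $\chi_j:=0$ elsewhere. Then (1) holds. As $s\downarrow0$, $\chi_j$ tends to $1$ smoothly on compact subsets of the interior of $U_j$. This gives (2).
\end{proof}

We say that a finite family $u_1,\dots,u_m\in\D$ is \emph{approximable} (for the fixed $\lambda$) if for every $\eta>0$ there is $A\in\Obl$ such that
\begin{equation}\label{approx}
u_i\le R^A_\lambda(\lambda-L)u_i+\eta\quad\text{on }\{d>\eta\},\qquad1\le i\le m .
\end{equation}

\begin{theorem}\label{toy}
Let $f_i\in L^\infty(\Omega)$ and
\[
u_i=R^D_\lambda f_i+K\sum_{j=0}^Nb_{ij}\theta_j,\qquad1\le i\le m .
\]
Suppose that $b_{i0}<0$ and $\gamma_1u_i(p_j)>0$ for all $i$ and all $j\ge1$. Then the family $(u_i)$ is approximable.
\end{theorem}

\begin{proof}
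Fix $\ell\ge1+\max|b_{ij}|$. With $\chi_j$ as in Lemma \ref{wada} put
\[
\chi:=\sum_{j=0}^N\chi_j,\qquad\tilde v_i:=-\ell+\sum_{j=0}^N(b_{ij}+\ell)\chi_j,\qquad\tilde u_i:=R^D_\lambda f_i+K\tilde v_i .
\]
The supports are disjoint and $b_{ij}+\ell\ge1$, so
\begin{equation}\label{mono}
\nG\chi\cdot\nG\tilde v_i\ge|\nG\chi|^2 .
\end{equation}
The critical set of $\chi$ consists of $Z:=\{\chi=0\}$, of $p_1,\dots,p_N$, and of the maximum point $p_0$ of $\chi_0$.

Along the sequence, $\tilde v_i\to\gamma_0u_i$ weak$^*$, and in $C^2$ near $p_1,\dots,p_N$. Hence $\tilde u_i\to u_i$ locally uniformly in $\Omega$. By \eqref{kernel} and \eqref{levy}, $\gamma_1\tilde u_i(p_j)\to\gamma_1u_i(p_j)>0$ for $j\ge1$.

Next, $0\le\chi\le1$ and $\chi\to1$ weak$^*$, so $\chi\to1$ in $L^1(\Gamma)$. At a point $z\in Z$ the function $\tilde v_i$ takes its minimum value $-\ell$. For every small $\rho>0$, \eqref{levy} gives
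\[
P\tilde v_i(z)\ge\int_{|y-z|>\rho}\chi(y)k(z,y)\,d\sigma(y)\ge\frac c\rho-\frac C{\rho^{n}}\,\|1-\chi\|_{L^1(\Gamma)} .
\]
Thus $\min_Z\gamma_1\tilde u_i\to+\infty$.

Given $\eta$, we can therefore fix a member of the sequence for which $u_i\le\tilde u_i+\eta$ on $\{d>\eta\}$ and $\gamma_1\tilde u_i>0$ on $Z\cup\{p_1,\dots,p_N\}$. Since $\tilde v_i(p_0)=b_{i0}<0$, a large multiple $q$ of $\chi_0$ makes $\gamma_1\tilde u_i-q\tilde v_i$ positive on the whole critical set of $\chi$, and hence on a neighbourhood of it. Outside this neighbourhood $|\nG\chi|$ is bounded below. By \eqref{mono}, for large $\kappa$,
\[
\gamma_1\tilde u_i+\kappa\nG\chi\cdot\nG\tilde v_i-q\tilde v_i>0\quad\text{on }\Gamma,\qquad1\le i\le m .
\]
By \eqref{comp}, $\tilde u_i\le R^A_\lambda f_i$ for $A=A_{\nG(\kappa\chi),\,q}$. This proves \eqref{approx}.
\end{proof}

\section{Markovian extensions on smooth domains}

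We begin with two properties shared by all Markovian extensions.

\begin{lemma}\label{compact}
$\ExM$ is compact.
\end{lemma}

\begin{proof}
Let $\psi\ge0$ be a smooth cutoff, equal to $1$ near $\Gamma$ and supported in a collar where $d$ is smooth. For small $\eps$ put $v:=\psi\int_0^d\min\{t,\eps\}\,dt$. Then $0\le v\le C\eps$ and $Lv\ge c1_{\{d<\eps\}}-C\eps$. By Lemma \ref{basic}(3), $R^A_1(1-L)v\ge0$. Hence
\[
R^A_11_{\{d<\eps\}}\le C\eps\qquad\text{for all }A\in\ExM .
\]
So $\int_{\{d<\eps\}}|T^A_1g|\le C\eps\|g\|_1$ for $g\in L^1(\Omega)$. By \eqref{proper}, the difference between $T^A_1g$ and the Dirichlet solution with datum $g$ solves $(1-L)h=0$, and it is bounded in $L^1$. Interior estimates now show that $\{T^A_1g:A\in\ExM\}$ is relatively compact in $L^1(\Omega)$.

Any sequence in $\ExM$ thus has a subsequence along which $T_1^{A_k}$ converges strongly. By \eqref{proper} the limit has dense range. By \cite[III.4.9]{EN} it is the resolvent of a strongly continuous semigroup, which is the strong limit of the given semigroups. Positivity, contractivity and \eqref{proper} pass to the limit.
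\end{proof}

Since $L(d^2)=2a\nabla d\cdot\nabla d+2d\,Ld$, there is a collar of $\Gamma$ in which
\begin{equation}\label{collar}
L(d^2)\ge c,\qquad|Ld|\le C .
\end{equation}

\begin{lemma}\label{nec}
A subsolution for $A\in\ExM$ has no Hopf maximum.
\end{lemma}

\begin{proof}
Suppose that a subsolution $u$ satisfies \eqref{hopf}, and let $M=M(u)$. Let $v\ge0$ be smooth on $\bar\Omega$ and equal to a large multiple of $d^2$ near $\Gamma$. By \eqref{collar}, for some small $\eps$,
\[
L(u+v)\ge1\quad\text{and}\quad u+v\le M-\delta d/2\qquad\text{on }\{d<2\eps\}.
\]
Choose $\varphi\in C_c^\infty(\Omega)$ non-negative, zero on $\{d<\eps\}$, and so large on $\{d\ge2\eps\}$ that $w:=u+v-\varphi$ satisfies $w\le M-\delta\eps/2$ on $\{d\ge\eps\}$. For large $\lambda$ we then have $\lambda M\ge1$ and $(\lambda-L)w\le\lambda M-1$ on all of $\Omega$. But $w$ is a subsolution, by Lemma \ref{basic}(3) and because $\varphi\in\D(A)$. So $w\le M-1/\lambda$, which contradicts $M(w)=M$.
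\end{proof}

We turn to the converse. Fix $\lambda>0$. Since $\lambda R^A_\lambda1\le1$, a family $(u_i)$ is approximable provided that for each $\eta>0$ there is an approximable family $(u_i')$ with
\begin{equation}\label{replace}
u_i'\ge u_i-\eta\ \text{ on }\{d>\eta\},\qquad(\lambda-L)u_i'\le(\lambda-L)u_i+\eta .
\end{equation}
We use this twice, first to smooth the boundary values and then to reach the toy example.

Call a family $u_i=R^D_\lambda f_i+Kv_i$, with $f_i\in L^\infty(\Omega)$ and $v_i\in C^\infty(\Gamma)$, \emph{strict} if
\begin{equation}\label{strict}
v_\alpha(z)=\max_\Gamma v_\alpha\ge0\quad\Longrightarrow\quad\gamma_1u_\alpha(z)>0 .
\end{equation}

\begin{lemma}\label{smooth}
Let $u_1,\dots,u_m\in\D$ and suppose that no $u_\alpha$ has a Hopf maximum. Then for every $\eta>0$ there is a strict family $(u'_i)$ satisfying \eqref{replace}.
\end{lemma}

\begin{proof}
All estimates below are uniform in $\alpha$. We write $u=u_\alpha$ and $f=(\lambda-L)u$.

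\emph{Step 1.} Let $\eps$ be small, and suppose that the restriction of $u$ to $\{d=\eps\}$ attains a non-negative maximum at $x$. We claim that
\begin{equation}\label{layer}
\nabla u(x)\cdot\nabla d(x)\ge-C\eps .
\end{equation}
By \eqref{collar} there is $C_1$ such that $w:=u+C_1d^2+\delta d$ satisfies $Lw\ge0$ in $\{0<d<\eps\}$ whenever $0<\delta<\eps$. Clearly $M(w)=M(u)$.

The supremum of $w$ over $\{0<d\le\eps\}$ is larger than $M(u)$. If $M(u)\le0$, this is because $w(x)>0$. If $M(u)>0$, it is because \eqref{hopf} fails. By the maximum principle the supremum is attained on $\{d=\eps\}$, hence at $x$. So $\nabla w(x)\cdot\nabla d(x)\ge0$, and we let $\delta\to0$.

\emph{Step 2.} Extend the inward unit normal to a smooth field $X$ on $\bar\Omega$. For small $\eps$, the map $\Psi_\eps(x):=x+\eps X(x)$ is a diffeomorphism of $\bar\Omega$ onto $\{d\ge\eps\}$. The function $u\circ\Psi_\eps\in W^{2,p}(\Omega)$ solves
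\[
(\lambda J_\eps-\nabla\cdot a_\eps\nabla)(u\circ\Psi_\eps)=J_\eps\,f\circ\Psi_\eps .
\]
Here $J_\eps$ is the Jacobian, $a_\eps$ is symmetric, and $J_\eps-1$ and $a_\eps-a$ are $O(\eps)$ in every $C^l(\bar\Omega)$. Let $G^\eps,K^\eps,\gamma_1^\eps,P^\eps,k^\eps$ be the objects attached to this operator.

The second resolvent identity and \eqref{green} give
\begin{align*}
|G^\eps(x,y)-G(x,y)|&\le C\eps\int_\Omega|x-\xi|^{1-n}|\xi-y|^{1-n}\,d\xi\\
&\le C\eps|x-y|^{2-n}.
\end{align*}
Interpolate between this bound and \eqref{green} with $l=3$, on relative balls of radius $c|x-y|$ about $x$ and $y$. For $l=1,2$ we get
\[
|\nabla_{x,y}^l(G^\eps-G)(x,y)|\le C\eps^{1/3}|x-y|^{2-n-l}.
\]
So the Poisson kernels converge uniformly when the interior point stays in a compact set. Moreover, by \eqref{kernel},
\begin{equation}\label{kk}
k\le(1+C\eps^{1/3})\,k^\eps .
\end{equation}

Put $v^\eps:=\gamma_0(u\circ\Psi_\eps)\in C^{1,1/2}(\Gamma)$, so that $|v^\eps|\le\|u\|_\infty$. Write $u\circ\Psi_\eps=u_0^\eps+K^\eps v^\eps$. Since $J_\eps\,f\circ\Psi_\eps\to f$ in $L^p$, we have $u_0^\eps\to R^D_\lambda f$ in $W^{2,p}(\Omega)$. Hence $\gamma_1^\eps u_0^\eps\to\gamma_1R^D_\lambda f$ uniformly. Likewise $P^\eps1\to P1$ uniformly. It also follows that
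\[
u^\eps:=R^D_\lambda f+Kv^\eps\longrightarrow u\quad\text{locally uniformly in }\Omega .
\]
Note that $u^\eps$ depends linearly on $u$.

\emph{Step 3.} Suppose that $v^\eps$ attains a non-negative maximum at $z$. Put
\[
I:=\int_\Gamma\big(v^\eps(z)-v^\eps(y)\big)k(z,y)\,d\sigma(y),
\]
and define $I^\eps$ in the same way with $k^\eps$. Both integrands are non-negative. Since $\nG v^\eps(z)=0$, \eqref{layer} gives $\gamma_1^\eps(u\circ\Psi_\eps)(z)\ge-C\eps$. By \eqref{levy} for $P^\eps$, this implies
\[
I^\eps\le\gamma_1R^D_\lambda f(z)+v^\eps(z)P1(z)+o(1).
\]
In particular $I^\eps$ is bounded, so $I\le I^\eps+o(1)$ by \eqref{kk}. Therefore
\[
\gamma_1u^\eps(z)=\gamma_1R^D_\lambda f(z)+v^\eps(z)P1(z)-I\ge-o(1).
\]
As $\gamma_1R^D_\lambda1\ge c$, the family $u_i^\eps+\eta R^D_\lambda1$ satisfies \eqref{strict} for small $\eps$. Since $(\alpha,z)$ ranges over a compact set, \eqref{strict} is stable under small perturbations in $C^1(\bar\Omega)$. We may thus replace each $v_i^\eps$ by a smooth function close to it in $C^{1,1/3}(\Gamma)$. The resulting family is strict and satisfies \eqref{replace}.
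\end{proof}

\begin{lemma}\label{reduce}
Every strict family is approximable.
\end{lemma}

\begin{proof}
By \eqref{strict} and compactness there is $\delta>0$ such that
\begin{equation}\label{strict2}
v_\alpha(z)=\max_\Gamma v_\alpha\ge-\delta\quad\Longrightarrow\quad\gamma_1u_\alpha(z)\ge3\delta .
\end{equation}
Let $r$ be small and $h:=r^{2/3}$, so that $h^2\ll r\ll h$. Let $p_1,\dots,p_N$ be a maximal $h$-separated subset of $\Gamma$. Choose cutoffs $0\le\zeta_j\le1$ on $\Gamma$, equal to $1$ on $B(p_j,r)$ and supported in $B(p_j,2r)$, with $|\nG^l\zeta_j|\le Cr^{-l}$ for $l\le2$. By \eqref{kernel} and \eqref{levy},
\[
\kappa_j:=-1/P\zeta_j(p_j)\asymp r .
\]
Put $e_{ij}:=P[\zeta_j(v_i-v_i(p_j))](p_j)$. By \eqref{schauder},
\begin{equation}\label{e}
|e_{\alpha j}|\le Cr^{-1/3}\big(|\nG v_\alpha(p_j)|+r\big).
\end{equation}
Define $b_{i0}:=-\delta$ and, for $j\ge1$,
\[
b_{ij}:=v_i(p_j)+\kappa_j\big(\gamma_1u_i(p_j)-e_{ij}-\delta\big).
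\]
Then $|b_{ij}-v_i|\le Cr^{2/3}$ on the support of $\zeta_j$.

Consider $w_i:=v_i+\sum_{l\ge1}\zeta_l(b_{il}-v_i)$. The definition of $b_{ij}$ gives
\[
P[\zeta_j(b_{ij}-v_i)](p_j)=\delta-\gamma_1u_i(p_j).
\]
The terms with $l\ne j$ contribute to $Pw_i(p_j)$ at most
\[
Cr^{2/3}r^{n-1}\sum_{l\ne j}|p_j-p_l|^{-n}\le Cr^{n-1/3}h^{-n}=Cr^{(n-1)/3}
\]
in absolute value. So, for small $r$,
\begin{equation}\label{pos}
\gamma_1\big(R^D_\lambda f_i+Kw_i\big)(p_j)\ge\delta/2,\qquad1\le j\le N .
\end{equation}

We now check the hypothesis of Lemma \ref{minimax}. If $\max v_\alpha<-\delta$, then $b_{\alpha0}>\max v_\alpha$. Otherwise let $z$ be a maximum point of $v_\alpha$, and choose $p_j$ with $|p_j-z|\le h$. Then
\[
v_\alpha(p_j)\ge v_\alpha(z)-Ch^2,\qquad|\nG v_\alpha(p_j)|\le Ch .
\]
By \eqref{e}, $|e_{\alpha j}|\le Cr^{1/3}$. By \eqref{strict2} and the continuity of the functions $\gamma_1u_i$, for small $r$ and all such $\alpha$,
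\[
b_{\alpha j}\ge v_\alpha(z)-Cr^{4/3}+\delta\kappa_j>v_\alpha(z).
\]

Let $t_0,\dots,t_N$ be the partition of unity given by Lemma \ref{minimax}. With $\zeta_0:=0$ put
\[
\theta_j:=\zeta_j+\Big(1-\sum_l\zeta_l\Big)t_j,\qquad W_i:=\sum_{j=0}^Nb_{ij}\theta_j .
\]
The $\theta_j$ form a smooth partition of unity, and $\theta_j=1$ near $p_j$ for $j\ge1$. Moreover $W_i\ge w_i$, with equality near each $p_j$. By \eqref{levy}, inequality \eqref{pos} remains true with $W_i$ in place of $w_i$.

So the family $u_i':=R^D_\lambda f_i+KW_i$ is approximable, by Theorem \ref{toy}. Finally $W_i\ge v_i-Cr^{2/3}$, hence $u_i'\ge u_i-Cr^{2/3}$. This gives \eqref{replace} for small $r$.
\end{proof}

\begin{corollary}\label{finite}
If $u_1,\dots,u_m\in\D$ and no $u_\alpha$ has a Hopf maximum, then the family $(u_i)$ is approximable for every $\lambda>0$.
\end{corollary}

\begin{theorem}\label{cone}
For a convex cone $\mathscr C\subseteq\D$ the following are equivalent:
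\begin{enumerate}
\item no element of $\mathscr C$ has a Hopf maximum;
\item $\mathscr C$ consists of subsolutions for some $A\in\ExM$;
\item $\mathscr C$ consists of subsolutions for some $A$ in the closure of $\Obl$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma \ref{compact}, $\overline{\Obl}$ is a compact subset of $\ExM$, so (3) implies (2). By Lemma \ref{nec}, (2) implies (1).

Assume (1) and fix $\lambda$. For $u\in\mathscr C$ and $\eta>0$, the set
\[
\big\{A\in\overline{\Obl}:\ u\le R^A_\lambda(\lambda-L)u+\eta\ \text{ on }\{d>\eta\}\big\}
\]
is closed. By Corollary \ref{finite} these sets have the finite intersection property. So the set of $A\in\overline{\Obl}$ for which $\mathscr C$ consists of $\lambda$-subsolutions is compact and non-empty. By Lemma \ref{basic}(1) it decreases as $\lambda$ increases. Any point of the intersection over all $\lambda$ satisfies (3).
\end{proof}

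We can now prove the main result.

\begin{theorem}\label{main}
Let $\Omega\subset\RE^n$, $n\ge3$, be a bounded domain with smooth connected boundary.
\begin{enumerate}
\item A restriction $A$ of $A_{\max}$ is a Markovian extension if and only if $\D(A)$ is maximal among the linear subspaces of $\D$ that contain no function with a Hopf maximum.
\item $\ExM$ is compact and $\ExM=\overline{\Obl}$. Thus every Markovian extension is the limit of a sequence of problems
\[
\gamma_1u+\nG\phi_k\cdot\nG u-q_ku=0,\qquad\phi_k,q_k\in C^\infty(\Gamma),\quad q_k\ge0 .
\]
\item The conservative Markovian extensions are exactly the limits of such problems with $q_k=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Call a subspace of $\D$ admissible if none of its elements has a Hopf maximum. By Theorem \ref{cone}, the domain of each Markovian extension is admissible, and each admissible subspace lies in the domain of some $A'\in\overline{\Obl}$. In particular a maximal admissible subspace is such a domain.

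Now let $A\in\ExM$, and let $V\supseteq\D(A)$ be admissible. Then $V\subseteq\D(A')$ for some $A'\in\overline{\Obl}$, so $A\subseteq A'$. Both $1-A$ and $1-A'$ are bijections onto $L^\infty(\Omega)$, hence $A=A'$. This shows that $\D(A)$ is maximal and that $A\in\overline{\Obl}$. With Lemma \ref{compact}, (1) and (2) follow.

Statement (3) follows from Remark \ref{cons}, since the identity $R_11=1$ passes to limits.
\end{proof}

\begin{remark}
The connectedness of $\Gamma$ was used only in Lemma \ref{wada}. The functions $u_i'$ in the proof of Lemma \ref{reduce} are $\lambda$-subsolutions for $A_\theta$. So, if $\Gamma$ is not connected, the same proof gives Theorem \ref{main}(1), and shows that the extensions $A_\theta$ are dense in $\ExM$.
\end{remark}

\section{Markovian extensions on arbitrary domains}

In this section $\Omega\subseteq\RE^n$, $n\ge3$, is any connected open set. The matrix $a$ is smooth and positive definite in $\Omega$, with no condition at the boundary or at infinity. A Markovian operator on an open subset $U$ is regarded as one on $\Omega$, by letting its semigroup act as the identity on $L^1(\Omega\setminus U)$.

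Let $\Omega_k$ be an increasing sequence of smooth bounded domains with $\bar\Omega_k\subset\Omega$, whose union $\Omega'$ has null complement in $\Omega$. Fix a sequence in $C_c^\infty(\Omega')$ that is dense in $C_0(\Omega')$. Let $\mathscr F_k$ be the finite set consisting of the constant $-1$ and of the functions $\pm f$, where $f$ is among the first $k$ terms of the sequence and has support in $\Omega_k$.

\begin{lemma}\label{crit}
Let $A$ be Markovian on $\Omega$. Let $A_k$ be Markovian on $\Omega_k$, and suppose that the non-negative functions in $C_c^\infty(\Omega_k)$ are subsolutions for $A_k$. If
\begin{equation}\label{onesided}
R^A_1f\le\liminf_kR^{A_k}_1f\quad\text{a.e.\ on }\Omega',\qquad f\in\textstyle\bigcup_k\mathscr F_k,
\end{equation}
then $A_k\to A$.
\end{lemma}

\begin{proof}
It suffices to test on non-negative $g\in C_c(\Omega')$. The functions $h_k:=T_1^{A_k}g$ are non-negative and bounded in $L^1$. By hypothesis, $(1-L)h_k$ is a positive distribution in $\Omega_k$. It is therefore a measure, whose mass on each compact set is bounded uniformly in $k$. By interior elliptic estimates, $(h_k)$ is relatively compact in $L^1_{\rm loc}(\Omega')$.

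By \eqref{onesided} for the functions $\pm f$, the only limit point is $T^A_1g$. By \eqref{onesided} for $-1$, we have $\limsup\|h_k\|_1\le\|T^A_1g\|_1$. Hence $h_k\to T^A_1g$ in $L^1(\Omega)$.
\end{proof}

\begin{theorem}\label{arb}
Suppose that each $\partial\Omega_k$ is connected. Then every Markovian extension $A$ on $\Omega$ is the limit of a sequence of operators $A_{\nG\phi_k,\,q_k}$ on $\Omega_k$. If $A$ is conservative, one can take $q_k=0$.
\end{theorem}

\begin{proof}
Fix $k$, write $\mathscr F_k=\{f_1,\dots,f_m\}$ and put $u_i:=R^A_1f_i$. These functions are smooth in $\Omega$. Each $f_\alpha$ is non-positive outside a fixed compact subset of $\Omega_k$.

Let $S\subset\Omega_k$ be a thin strip along $\partial\Omega_k$. Choose $\zeta\in C_c^\infty(\Omega_k)$ with $0\le\zeta\le1$ and $\zeta=1$ on a neighbourhood of $\Omega_k\setminus S$. Since $A_{\min}\subseteq A$, the function $w:=(1-\zeta)u_\alpha$ belongs to $\D(A)$. It satisfies $(1-L)w\le0$ outside $S$. By Lemma \ref{basic}(2), $w\le\sup_Su_\alpha^+$. Shrinking $S$ we obtain
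\[
u_\alpha\le\max_{\partial\Omega_k}u_\alpha^+\qquad\text{on }\Omega\setminus\Omega_k .
\]
So, at a point where $u_\alpha|\partial\Omega_k$ attains a positive maximum, the normal derivative pointing into $\Omega_k$ is non-negative. Hence $u_\alpha|\Omega_k$ has no Hopf maximum.

Corollary \ref{finite}, applied on $\Omega_k$, gives $A_k=A_{\nG\phi_k,\,q_k}$ such that $u_i\le R_1^{A_k}f_i+1/k$ at the points of $\Omega_k$ at distance greater than $1/k$ from $\partial\Omega_k$. Thus \eqref{onesided} holds, and Lemma \ref{crit} applies. The last assertion follows as in Remark \ref{cons}.
\end{proof}

\begin{remark}\label{exist}
Every domain admits such a sequence. Choose a complete Riemannian metric on $\Omega$. The complement of the cut locus of a point has full measure and is diffeomorphic to $\RE^n$, so the $\Omega_k$ can be taken diffeomorphic to balls.

If $\Omega'=\Omega$, the converse of Theorem \ref{arb} also holds. Any Markovian operator that is a limit of oblique derivative problems on the $\Omega_k$ satisfies \eqref{proper}, and so is a Markovian extension.
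\end{remark}

Dropping the requirement $A_{\min}\subseteq A$ allows jumps from the boundary into the interior, as in the return processes studied in \cite{AKK}. These too are limits of oblique reflections, if the subdomains may depend on the process.

\begin{theorem}\label{jumps}
Every Markovian operator $A\subseteq A_{\max}$ is the limit of a sequence of operators $A_{\nG\phi_k,\,q_k}$ on smooth relatively compact subdomains of $\Omega$.
\end{theorem}

\begin{proof}
Let $\Omega_k$ exhaust $\Omega$, with boundaries that need not be connected. Fix $k$ and define $f_i$ and $u_i$ as in the previous proof. Let $S\subset\Omega_k$ be a non-empty compact set outside which every $f_i$ is non-positive. By Lemma \ref{basic}(2), $u_\alpha\le\max_Su_\alpha^+$ on $\Omega$.

Choose $\psi\in C_c^\infty(\Omega_k)$ with $\psi=1$ on $S$, and put $u_i':=u_i+\eta(\psi-1)$ with $\eta>0$. For a sufficiently dense finite set $\{x_1,\dots,x_N\}\subseteq S$ and for all $\alpha$,
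\[
\max_{\partial\Omega_k}u_\alpha'<\max\{0,u'_\alpha(x_1),\dots,u'_\alpha(x_N)\}.
\]
Lemma \ref{minimax} gives smooth $t_j\ge0$ on $\partial\Omega_k$, with $\sum_{j=1}^Nt_j\le1$, such that
\[
\gamma_0u_i'\le\Theta u_i',\qquad\text{where }\ \Theta u:=\sum_{j=1}^Nt_j\,u(x_j).
\]

Let $A_k$ be the realization of $L$ on $\Omega_k$ with the condition $\gamma_0u=\Theta u$. Since $\|\Theta K\|<1$ in the supremum norm, its resolvent is $\sum_{l\ge0}(K\Theta)^lR^D_\lambda$, and every smooth $u$ with $\gamma_0u\le\Theta u$ is a subsolution. This applies to $-1$, to non-negative test functions and to the $u_i'$. Hence $A_k$ is a Markovian extension on the punctured domain $\Omega_k\setminus\{x_1,\dots,x_N\}$. If $\eta$ was chosen small enough, then $u_i\le R_1^{A_k}f_i+1/k$ on $\Omega_k$.

By Lemma \ref{crit}, $A_k\to A$. By Theorem \ref{arb} and Remark \ref{exist}, applied to the punctured domain, each $A_k$ is a limit of oblique derivative problems. A diagonal sequence completes the proof.
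\end{proof}

\section{Wentzell-type boundary conditions}

We return to a bounded domain with smooth connected boundary. Let $B$ be a linear map from $C^\infty(\Gamma)$ to the real functions on $\Gamma$ that satisfies the positive maximum principle:
\[
v(z)=\max_\Gamma v>0\quad\Longrightarrow\quad Bv(z)\le0 .
\]
For instance, $B$ may be the sum of a degenerate elliptic operator, a drift, a killing term and a L\'evy integral on $\Gamma$. The coefficients need be neither bounded nor continuous. The corresponding Wentzell-type condition is
\begin{equation}\label{went}
\gamma_1u+B\gamma_0u=0 .
\end{equation}

\begin{corollary}\label{wentzell}
There is a Markovian extension $A$, which is a limit of oblique derivative problems, for which every $u\in C^\infty(\bar\Omega)$ with $\gamma_1u+B\gamma_0u\ge0$ is a subsolution. In particular $\D(A)$ contains all smooth solutions of \eqref{went}.
\end{corollary}

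\begin{proof}
Such functions form a convex cone. At a point where $\gamma_0u$ attains a positive maximum we have $\gamma_1u\ge-B\gamma_0u\ge0$, which excludes \eqref{hopf}. Apply Theorem \ref{cone}.
\end{proof}

\begin{remark}
The subsolution property is the resolvent form of the submartingale problem of \cite{SV}. Under continuity hypotheses, Markov solutions of such problems can also be obtained by selection \cite{CK}. We do not claim uniqueness. However, suppose that the closure of $L$ on the smooth solutions of \eqref{went} generates a Feller semigroup on $C(\bar\Omega)$. Then its resolvent agrees with $R^A_\lambda$ on a dense subspace of $C(\bar\Omega)$, hence on all of it. So $A$ is unique, and this Feller semigroup is a limit of oblique reflections.
\end{remark}

\begin{example}
Let $\Omega$ be the unit ball. The Dirichlet integral on
\[
\{u\in H^1(\Omega):\gamma_0u(z)=\gamma_0u(-z)\}
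\]
is a Dirichlet form. It defines a conservative self-adjoint Markovian extension of the Laplacian, in which antipodal points are glued. By Theorem \ref{main}(3), the resulting diffusion on projective space is a limit of obliquely reflected Brownian motions in the ball. Likewise, by Theorem \ref{arb} applied to the cube with periodic conditions, Brownian motion on the flat torus is a limit of obliquely reflected Brownian motions in any smooth convex exhaustion of the cube.
\end{example}

\begin{example}
Let $E\subset\Gamma$ be any Borel set such that both $E$ and its complement have interior points, say $z_1$ and $z_0$. Let $h$ be the bounded solution of $Lh=0$ with boundary values $1_E$. It is smooth up to the boundary near $z_0$ and $z_1$. Add a smooth function vanishing on $\Gamma$, so that the sum $u$ satisfies $\gamma_1u(z_1)>0>\gamma_1u(z_0)$.

No linear combination of $1$ and $u$ has a Hopf maximum. Hence $u$ lies in the domain of a conservative Markovian extension. By Theorem \ref{main}(3), $u$ is the locally uniform limit in $\Omega$ of solutions of
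\[
(1-L)u_k=f,\qquad\gamma_1u_k+\nG\phi_k\cdot\nG u_k=0,
\]
with a fixed bounded $f$. Since $u$ has boundary values $1_E$, solutions of the oblique derivative problem have no modulus of continuity on $\bar\Omega$ that is independent of the reflection field.
\end{example}

\end{document}
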